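# The quasi-symmetry conjecture fails for smooth metrics in every dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed connected manifold of dimension $n\ge3$ carries a $C^\infty$ metric with a sequence of Laplace eigenfunctions satisfying $\operatorname{Vol}\{u_\lambda>0\}\le\lambda^{-\delta}$. On the sphere the metric can be arbitrarily close to the round one. This disproves the quasi-symmetry conjecture. More generally, the sign of the eigenfunctions can be prescribed at a resolution finer than the wavelength by a power of $\lambda$, outside a set of polynomially small volume. It follows that Yau's upper bound for the nodal volume fails by a power of $\lambda$ on every such manifold, including in dimensions three and four.

## 1. Introduction

### 1.1. Known results

Let $(M,g)$ be a closed connected Riemannian $n$-manifold, and let $u$ be a real eigenfunction, $\Delta u+\lambda u=0$, $\lambda>0$. The *quasi-symmetry conjecture* (see [LM]) asserts that for every smooth metric
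$$c_g\le \frac{\operatorname{Vol}\{u>0\}}{\operatorname{Vol}\{u<0\}}\le C_g .$$
Donnelly and Fefferman [DF] proved it for real analytic metrics. A proof for smooth surfaces, by Logunov and Nazarov, is reported in [MW]. Martínez and Torres de Lizaur [MT] showed that the ratio need not tend to $1$.

The local version asks for the proportion of $\{u>0\}$ in a ball centred on the nodal set. On smooth surfaces, Nazarov, Polterovich and Sodin [NPS] proved the lower bound $c/(\log\lambda\sqrt{\log\log\lambda})$. In higher dimensions Mangoubi [M1] proved the bound $c\lambda^{-(n-1)/2}$. In [M2], motivated in part by the search for a real-variable proof of the logarithmic bound, he estimated the volumes of individual local nodal domains; see [CLMM] for smooth metrics. Wang [W] recently proved the sharp bound $c(\log(1+N))^{1-n}$ for Euclidean harmonic functions with doubling index $N$.

Yau's related conjecture $\mathcal H^{n-1}\{u=0\}\asymp\sqrt\lambda$ holds for analytic metrics [DF]. For smooth metrics Logunov [L] proved the lower bound and a polynomial upper bound. Two recent preprints disprove the conjectured upper bound. In [O1] the ratio $\mathcal H^{n-1}\{u=0\}/\sqrt\lambda$ is unbounded, without a rate, on $S^3$ and $S^2\times\mathbb T^2$. In [O2] it grows like a power of $\lambda$ on $S^4\times S^1$, and hence on products with this manifold.

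### 1.2. New results

**Theorem 1.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$. There are a $C^\infty$ metric $g$ on $M$ and $\delta>0$ with the following properties.*

*(a) Along a sequence of eigenfunctions with $\lambda_j\to\infty$,*
$$\operatorname{Vol}\{u_j>0\}\le\lambda_j^{-\delta}.$$

*(b) Along another such sequence, $\mathcal H^{n-1}\{u_j=0\}\ge\lambda_j^{1/2+\delta}$.*

*(c) For every measurable $E\subset M$ there is a sequence of eigenfunctions with $\operatorname{Vol}(E\,\triangle\,\{u_j>0\})\to0$.*

*If $M=S^n$, then $g$ can be chosen in any $C^\infty$ neighbourhood of the round metric.*

Part (a) disproves the quasi-symmetry conjecture. It also shows that the logarithmic bound of [NPS] has no analogue for smooth metrics when $n\ge3$. A power of $\lambda$ must be lost, even for the whole positivity set in a ball of fixed radius. Our exponent $\delta$ is very small, and we do not try to optimize it.

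All three parts follow from one statement.

**Theorem 2.** *Let $M$ be as above. There are a metric $g_0$ (round if $M=S^n$), a set $\mathcal G\ni g_0$ of smooth metrics that is complete in the $C^\infty$ topology, and $\epsilon,\delta>0$ with the following property.*

*For each real $k\ge1$ let $E_k^+,E_k^-\subset M$ be measurable sets, possibly empty, with $\operatorname{dist}_{g_0}(E_k^+,E_k^-)\ge k^{-1-\epsilon}$. Then for every $g$ in a residual subset of $\mathcal G$ there are arbitrarily large $k$ and eigenfunctions $u$ of $g$, with $|\lambda-k^2|<1$, such that*
$$\operatorname{Vol}_{g_0}\big(E_k^+\cap\{u\le0\}\big)+\operatorname{Vol}_{g_0}\big(E_k^-\cap\{u\ge0\}\big)<k^{-\delta}.\tag{1}$$

*Proof of Theorem 1.* By Baire's theorem, a dense set of $g\in\mathcal G$ satisfies Theorem 2 for countably many families $(E_k^\pm)$ at once. We decrease $\delta$ at the end.

For (a), take $E_k^+=\emptyset$ and $E_k^-=M$. For (c), take $E^+_k=F$ and $E_k^-=\{\operatorname{dist}_{g_0}(\cdot,F)>1/k\}$, where $F$ runs over a countable family of compact sets that is dense in measure.

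For (b), work in a coordinate cube $(0,1)^n$. Choose $s\asymp k^{-1-\epsilon}$, with a large implied constant and $1/(4s)\in\mathbb N$. Let $E_k^+$ be the union of the slabs $4is<x_1<(4i+1)s$, and let $E_k^-$ be its translate by $2s$. A segment $(4is,(4i+3)s)\times\{x'\}$ containing no zero of $u$ contributes length at least $s$ to the sets in (1). Projecting the nodal set along these segments, for each $i$, shows that its Euclidean $(n-1)$-measure is at least $(1/4-Ck^{-\delta})/s$. ∎

### 1.3. The method

We construct an envelope $\phi$ and an eigenfunction whose oscillating part has size about $e^{k\phi}$. Suppose that $k\phi$ has a well that is much narrower than the wavelength $1/k$ and has depth at least $ck^{\epsilon}$. We put a positive local solution of $\Delta v+k^2v=0$ into the well and cut it off on the rim. The cutoff error is negligible compared with $e^{k\phi}$, while $v$ dominates at the bottom of the well. So we can choose the sign there.

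The main task is to fill almost all of $M$ with such wells. This requires $|\nabla\phi|$ to be a power of $k$ on almost all of $M$. We achieve it by a corrugation that can be repeated even where the previous corrugation made matters worse. Supermartingale estimates show that most points recover quickly.

The passage from an envelope to an eigenfunction follows the scheme of [O1, O2]. That scheme includes the Hessian condition below, transverse corrugations, gluing to a spherical harmonic, random sums of complex-phase wave packets (compare [DSZ]), the corrections of the metric, and the reduction to a simple eigenvalue. The new ingredients are the wells, the corrugation with recovery, and the use of non-smooth envelopes that vary below the wavelength. We prove everything we need and use no result from those preprints.

## 2. The initial envelope

For a smooth function $\phi$ with $p=\nabla\phi\ne0$, define its *margin*
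$$m(\phi)=\max_{e\perp p,\ |e|=1}\nabla^2\phi(e,e)+\frac{\nabla^2\phi(p,p)}{1+|p|^2}.$$
Tensor norms are operator norms. For $0<\ell,\sigma\le1$, call $\phi$ *$(\ell,\sigma)$-regular* on a set if, at each point of the set, $\nabla\phi\neq0$ and
$$\ell|\nabla^2\phi|\le|\nabla\phi|,\qquad \ell^2|\nabla^3\phi|\le|\nabla\phi|,\qquad \ell\,m(\phi)\ge\sigma|\nabla\phi|.$$
Such a function is also $(t\ell,\sigma')$-regular whenever $0<t\le1$ and $\sigma'\le t\sigma$.

Write $S^n\subset\mathbb C\times\mathbb R^{n-1}$, with complex coordinate $z$.

**Lemma 3.** *There are a metric $g_0$ (round if $M=S^n$), a closed curve $\gamma$, a number $\eta_0>0$, and smooth functions $\phi_0^\pm$ on $M$ with the following properties. Put $d=\operatorname{dist}_{g_0}(\cdot,\gamma)$ and $\phi_0=\max(\phi_0^+,\phi_0^-)$.*

*(i) A neighbourhood of $\gamma$ is isometric to a neighbourhood of the circle $\{|z|=1\}\subset S^n$. There $|z|=\cos d$ and $\phi_0^\pm=-a\sin^2d$, with $0<a\le1/4$.*

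*(ii) Outside a compact subset $\Sigma$ of a smooth hypersurface, $\phi_0$ coincides locally with one of $\phi_0^\pm$.*

*(iii) Let $\mathcal G_0$ be the set of smooth metrics $g$ that equal $g_0$ in some neighbourhood of $\gamma$ and satisfy $\|g-g_0\|_{C^3}<\eta_0$. Uniformly in $g\in\mathcal G_0$, off $\gamma$ and within distance $c$ of $\{\phi_0=\phi_0^\pm\}$,*
$$cd\le|\nabla\phi_0^\pm|\le Cd,\qquad m(\phi_0^\pm)\ge cd^2 .$$

*Proof.* It suffices to find $g_0$ and $f^\pm$ satisfying (i) with $a=1$, (ii), and the following condition.

(∗) At each point off $\gamma$ where $f^\pm=\max(f^+,f^-)$, we have $df^\pm\ne0$, and $\nabla^2f^\pm$ is positive on some vector of $\ker df^\pm$.

Indeed, near $\gamma$ the Hessian of $-\sin^2d$ equals $2\sin^2d$ on the unit vector in the direction of $\arg z$. Together with (∗) and compactness, this gives $m(af^\pm)\ge cad^2-Ca^3d^2$. So (iii) holds for $g_0$ and $\phi_0^\pm=af^\pm$ if $a$ is small. For $g\in\mathcal G_0$, the difference $g-g_0$ and its first derivatives are $O(\eta_0d^2)$, and $\ker df^\pm$ does not depend on the metric. Hence (iii) persists for small $\eta_0$.

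*The sphere.* Write $z=x_1+ix_2$. Put $f=|z|^2-1$ and $f^\pm=f\pm\eta\chi x_1$, where the cutoff $\chi$ equals $1$ for $|z|\le1/4$ and $0$ for $|z|\ge1/2$. For $|z|\ge1/2$, condition (∗) follows from the computation above. For $|z|\le1/2$, the Hessian of $f$ has two eigenvalues that are at least $1$. For small $\eta$, the Hessian of $f^\pm$ is therefore positive on some vector of every hyperplane. Finally, $df^\pm\ne0$ for $1/4\le|z|\le1/2$ if $\eta$ is small, and for $|z|\le1/4$ the form $df^\pm=(2x_1\pm\eta)dx_1+2x_2dx_2$ is nonzero when $\pm x_1\ge0$.

*General $M$.* Embed a round tube about a circle $\gamma$ in $M$. Its complement is connected. So $-\sin^2d$ extends from the tube to a function $f$ that is negative and Morse off $\gamma$ and has no local maximum off $\gamma$ (cancel the local maxima as in [Mi, Theorem 8.1]). Near each critical point off $\gamma$, choose coordinates with
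$$f=\text{const}+x_1^2+\sum_{j\ge2}\pm x_j^2 .$$
In these disjoint charts put $f^\pm=f\pm\eta\chi x_1$, where the cutoff $\chi$ equals $1$ near the critical point. Elsewhere put $f^\pm=f$. Fix $\eta$ so small that the Euclidean product $\nabla f\cdot\nabla f^\pm$ is positive in the charts wherever $\chi<1$.

Choose a metric $g_1$ that is round on the tube and is given in each chart by
$$dx_1^2+e^{6x_1\chi_1/\eta}dx_2^2+e^{-6x_1\chi_1/\eta}dx_3^2+\sum_{j\ge4}dx_j^2 .$$
Here $\chi_1=1$ near the critical point and $\operatorname{supp}\chi_1\subset\{\chi=1\}$. Where $\chi=1$ and $\pm x_1\ge0$, we have $\partial_1f^\pm\neq0$ and $\langle\nabla f,\nabla f^\pm\rangle=|\nabla f|^2+2\eta|x_1|$. Thus $\langle\nabla f,\nabla f^\pm\rangle>0$ at all points relevant to (∗), except the critical points of $f$. At those points $\nabla^2f^+(\partial_2,\partial_2)\ge1$ and $\nabla^2f^-(\partial_3,\partial_3)\ge1$. So (∗) holds near them, and it also holds in the tube.

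Choose $c>0$ with $\{f\ge-c\}$ inside the tube. Let $\Theta$ be smooth and nondecreasing, with $\Theta=0$ near $0$ and $\Theta'>0$ on $(-\infty,-c]$. Replacing $g_1$ by $g_0=e^{2t\Theta(f)}g_1$ adds $t\Theta'(f)\langle\nabla f,\nabla f^\pm\rangle g_1$ to the Hessian of $f^\pm$ on $\ker df^\pm$. By compactness, (∗) holds for large $t$. ∎

We let $\mathcal G$ be the $C^\infty$ closure of $\mathcal G_0$. In Sections 3 and 4 the metric is any $g\in\mathcal G_0$, and all constants are uniform in $g$.

## 3. Two ways to modify an envelope

Fix finitely many disjoint open sets with piecewise smooth boundaries that cover $M$ up to a null set, each relatively compact in a chart. Cubes are half-open dyadic cubes in these charts. We write $2Q$ for the closed concentric double of $Q$, and $|Q|$ for its coordinate volume.

Put $\alpha=1/3200$. A small constant $\sigma_*>0$ will be fixed in Lemma 4.

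A *cell* is a cube $Q$ of side $r=r_Q$, together with a number $\sigma=\sigma_Q\in[r^{1/8},\sigma_*]$ and a smooth function $\phi_Q$ that is $(r\sigma^{-8},\sigma)$-regular on $2Q$. Its *slope* $P=P_Q$ is defined by
$$P^{-1}=\frac1{|Q|}\int_Q|\nabla\phi_Q|^{-1}dx .$$
The cell is *ripe* if $\sigma\ge\sigma_*^2$.

A *move* on $Q$ consists of a Lipschitz function $w_Q$ supported in the interior of $Q$, and a partition of $Q$, up to a null set, into countably many cells $Q'$, its *children*. We require $2Q'\subset Q$ and $\phi_{Q'}=\phi_Q+w_Q$ on $2Q'$. Put $\rho_{Q'}=r_{Q'}/r_Q$, and let $\mathbb E$ denote the average over the children, weighted by volume. Our moves will have these properties.

- **(M1)** $|w_Q|\le CPr$, and $\operatorname{dist}(\operatorname{supp}w_Q,\partial Q)\ge c\sigma r$.
- **(M2)** For each $x\in Q$ there is a $(c\sigma^5r,c\sigma^{15})$-regular function $\tilde\phi$ on $B(x,cr)$, with $|\nabla\tilde\phi|\asymp P$ and $\tilde\phi\le\phi_Q+w_Q$, and with equality at $x$.
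- **(M3)** Each child satisfies $\rho_{Q'}\le\frac12$, $\ \sigma_{Q'}\ge\rho_{Q'}^{1/8}$, $\ P_{Q'}\ge cP$, and $P_{Q'}r_{Q'}\le\frac12Pr$.

To *normalize* a cell with centre $x_Q$, use the coordinates $y=(x-x_Q)/r$, the metric $r^{-2}g$, and the function $\psi=(\phi_Q-\phi_Q(x_Q))/(Pr)$. Then $(r/P)\,m(\phi_Q)$ equals
$$m_P(\psi)=\max_{e\perp\nabla\psi,\ |e|=1}\nabla^2\psi(e,e)+\frac{\nabla^2\psi(\nabla\psi,\nabla\psi)}{P^{-2}+|\nabla\psi|^2}.$$
On $2Q=[-1,1]^n$, regularity gives
$$|\nabla\psi|=1+O(\sigma^8),\quad \nabla^2\psi=O(\sigma^8),\quad\nabla^3\psi=O(\sigma^{16}),\quad m_P(\psi)\ge\sigma^9|\nabla\psi|.\tag{2}$$
The $j$-th derivatives of the metric coefficients are $O(r^j)=O(\sigma^{8j})$ for $j=1,2$. Hence the components of $\nabla\psi$ vary by $O(\sigma^8)$ on $2Q$, and those of $\nabla^2\psi$ by $O(\sigma^{16})$.

**Lemma 4 (corrugation).** *If $\sigma_*$ is small enough, every cell admits a move satisfying (M1)–(M3) and*
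$$\mathbb E\,P_{Q'}^{-1}\le(1-c\sigma^{12})P^{-1},\tag{3}$$
$$\mathbb E\,\rho_{Q'}^{-16\alpha}\le\begin{cases}\sigma^{-120\alpha}&\text{if $Q$ is not ripe},\\ \Lambda&\text{if $Q$ is ripe},\end{cases}\tag{4}$$
*where $\Lambda\ge2$ is a constant.*

*Proof.* Normalize the cell. The constants in the estimates below do not depend on $\sigma_*$.

At the centre, let $e$ attain the maximum in $m_P(\psi)$. Since $n\ge3$, there is a linear function $l(y)$ whose differential at the centre has norm one and annihilates both $e$ and $\nabla\psi$.

Mollify the $1$-periodic extension of $\frac12(t-\frac12)^2$, $0\le t\le1$, at scale $\sigma$. This gives a function $f$ with $f'(t)=t-\frac12$ on $[\sigma,1-\sigma]$ and
$$|f|+|f'|\le C,\qquad |f''|\le C\sigma^{-1},\qquad|f'''|\le C\sigma^{-2}.$$
Let $\chi$ be a cutoff in $Q$ that vanishes within distance $\sigma$ of $\partial Q$, equals $1$ at distance at least $C\sigma$, and satisfies $|D^j\chi|\le C_j\sigma^{-j}$. Put
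$$w=\sigma^{12}\chi\, f(l/\sigma^6),\qquad\tilde\psi=\psi+w,\qquad w_Q=Pr\,w .$$
Then (M1) holds, and
$$\begin{aligned}dw&=\sigma^6\chi f'\,dl+O(\sigma^{11}),\qquad \nabla^3w=O(\sigma^{-8}),\\ \nabla^2w&=\chi f''\,dl\otimes dl+\sigma^6f'\,(d\chi\otimes dl+dl\otimes d\chi)+O(\sigma^{10}).\end{aligned}\tag{5}$$

*The margin survives everywhere.* At any point of $2Q$ we have $\nabla\tilde\psi=\nabla\psi(0)+O(\sigma^6)$. So there is a unit vector $\tilde e=e+O(\sigma^6)$ orthogonal to $\nabla\tilde\psi$. For $X\in\{\tilde e,\nabla\tilde\psi\}$ we have $dl(X)=O(\sigma^6)$, and (5) gives $\nabla^2w(X,X)=O(\sigma^{10})$. By (2), the contribution of $\nabla^2\psi$ to the margin, tested on these two vectors, is $m_P(\psi)(0)+O(\sigma^{14})$, uniformly in $P$. Thus $m_P(\tilde\psi)\ge\sigma^9/2$.

Together with (5), this shows that $\phi_Q+w_Q$ is $(\sigma^5r,\sigma^{15})$-regular on $2Q$. This proves (M2).

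*The margin improves on most of $Q$.* Let $G$ be the interior of the set where $\chi=1$ and $\operatorname{dist}(l/\sigma^6,\mathbb Z)\ge\sigma$. On $G$ the function $w$ is locally a quadratic polynomial, and
$$\nabla^2\tilde\psi=dl\otimes dl+O(\sigma^8),\qquad\nabla^3\tilde\psi=O(\sigma^8).$$
Testing on a unit vector $\nabla l+O(\sigma^6)$ orthogonal to $\nabla\tilde\psi$ gives $m_P(\tilde\psi)\ge1-O(\sigma^6)$. So $\phi_Q+w_Q$ is $(r/2,1/4)$-regular on $G$.

*The children.* Let $\rho_1$ be the largest power of $2$ with $2\rho_1\le\min(\sigma^7,\sigma_*^8)$. The *good* children are the dyadic subcubes of relative side $\rho_1$ whose doubles lie in $G$. Give them $\sigma_{Q'}=(2\rho_1)^{1/8}$.

The rest of $Q$ has relative volume $O(\sigma)$. Indeed, it lies in a boundary layer of width $C\sigma$ and in slabs of width $C\sigma^7$ spaced $\asymp\sigma^6$ apart. Partition it into the maximal dyadic cubes of relative side at most $\sigma^{125}$ whose doubles lie in $Q$. Give these *bad* children $\sigma_{Q'}=(\rho_{Q'}/\sigma^5)^{1/8}\le\sigma^{15}$. By the two regularity statements above, all children are cells, and (M3) holds.

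Bad children of relative side $\rho<\sigma^{126}$ lie within distance $C\rho$ of $\partial Q$. Since $16\alpha=1/200$,
$$\mathbb E\rho_{Q'}^{-16\alpha}\le\rho_1^{-16\alpha}+C\sigma^{1-126/200}+C\sum_{\rho<\sigma^{126}\text{ dyadic}}\rho^{1-1/200}\le\rho_1^{-16\alpha}+1 .$$
If $Q$ is not ripe, then $\rho_1\ge\sigma^7/4$, and the right side is at most $3\sigma^{-112\alpha}\le\sigma^{-120\alpha}$. If $Q$ is ripe, it is bounded in terms of $\sigma_*$. This proves (4).

*The slope increases.* By (5), $dw(\nabla\psi)=O(\sigma^{11})$. Therefore
$$|\nabla\tilde\psi|^{-1}=|\nabla\psi|^{-1}-\frac{dw(\nabla\psi)}{|\nabla\psi|^3}-\frac{|\nabla w|^2}{2|\nabla\psi|^3}+O(\sigma^{22}).$$
Integrate over $Q$. After integration by parts, the second term on the right contributes $O(\sigma^8\sup|w|)=O(\sigma^{20})$. The third contributes at most $-c\sigma^{12}$. This proves (3). ∎

From now on $\sigma_*$ is fixed, and constants may depend on it.

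**Lemma 5 (well).** *Every ripe cell for which $r$ and $1/P$ are small enough admits a move satisfying (M1)–(M3) and (4), after increasing $\Lambda$, together with the following objects:*

- *a number $t_Q$;*
- *a cutoff $\chi_Q\in C_c^\infty(\operatorname{int}Q)$ with $0\le\chi_Q\le1$ and $|D^j\chi_Q|\le C_jr^{-j}$;*
- *a union $D_Q$ of children, with $|D_Q|\ge c|Q|$ and $\chi_Q=1$ on $D_Q$.*

*Every function $\phi$ obtained from $\phi_Q+w_Q$ by further moves of the two kinds on descendants of $Q$ satisfies*
$$\phi\le t_Q-cPr\ \text{ on }D_Q,\qquad\phi\ge t_Q+cPr\ \text{ on }\overline{\{0<\chi_Q<1\}}.\tag{6}$$

*Proof.* Normalized ripe cells are bounded in $C^3$. Their $C^2$ limits as $r\to0$ and $P\to\infty$ form a compact set. Each limit consists of a constant inner product and a function $\psi\in C^2(2Q)$ with $3/4\le|\nabla\psi|\le4/3$ and $m_\infty(\psi)>0$. Here $m_\infty(\psi)$ is the largest trace of $D^2\psi$ on a $2$-plane containing $\nabla\psi$. We first treat one such limit.

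*Step 1: making all 2-plane traces positive near the centre.* Let $H=D^2\psi(0)$. Choose orthonormal coordinates $(y_1,y_2,y'')$ in which $\nabla\psi(0)$ is a positive multiple of $e_1$ and $H_{11}+H_{22}>0$. Fix $R>2|H|$. Below, $\chi$ denotes nonnegative, compactly supported cutoffs equal to $1$ near the origin. Put
$$W_1=\tfrac R2\,\chi(y_1,y_2)\,\chi(y''/t)\,|y''|^2 .$$
For small $t$, the $11$ and $22$ entries of $H+D^2W_1$ have positive sum everywhere, because $\partial_1^2W_1$ and $\partial_2^2W_1$ are $O(t^2)$. On a neighbourhood $O$ of the origin, the $11$ and $33$ entries have sum $H_{11}+H_{33}+R>0$. Next take
$$W_2=\tfrac R2\,\chi(y_1,y'')\,\chi(y_2/t')\,y_2^2,$$
supported in $O$, with $t'$ so small that adding $D^2W_2$ keeps this last sum positive on $O$.

Let $W=W_1+W_2$ and $X=H+D^2W$. Then $X_{11}+\max(X_{22},X_{33})$ has a positive lower bound on $\mathbb R^n$. Also $X(0)=H+R(I-e_1\otimes e_1)$ has positive trace on every $2$-plane.

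Put $\psi_1=\psi+\kappa^2W(y/\kappa)$. As $\kappa\to0$, on the support of the perturbation, $\nabla\psi_1\to\nabla\psi(0)$ and $D^2\psi_1-X(y/\kappa)\to0$ uniformly. Fix $\kappa$ small. Then $\nabla\psi_1\ne0$ and $m_\infty(\psi_1)>0$ on $2Q$, and $\partial_2\psi_1(0)=0$. On a small closed ball $B$ about $0$, all $2$-plane traces of $D^2\psi_1$ are positive, $\partial_1\psi_1>1/2$, and $|\nabla\psi_1|<2$.

*Step 2: digging the well.* With $\chi$ supported in $B$, put
$$\psi^\pm=\psi_1+\chi\cdot(\pm\eta y_2+L_s),\qquad L_s=\tfrac s2\log\big(|y|^2+10^{-4}s^2\big).$$
Take $\eta>0$ small, and then $s>0$ much smaller. The Hessian of $L_s$ has nonnegative trace on every $2$-plane, and $L_s\to0$ in $C^2$ away from the origin. So all $2$-plane traces of $D^2\psi^\pm$ are positive on $B$.

For $|y|\ge10s$ we have $|\nabla L_s|\le1/10$, so $\partial_1\psi^\pm>0$ on this part of $B$. For $|y|\le10s$ and $\pm y_2\ge0$, we have $\pm\partial_2L_s\ge0$, so $\pm\partial_2\psi^\pm\ge\eta-o(1)>0$. Consequently
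$$\nabla\psi^\pm\ne0\quad\text{and}\quad m_\infty(\psi^\pm)>0\qquad\text{on }2Q\cap\{\pm y_2\ge0\}.\tag{7}$$

The function $\tilde\psi=\max(\psi^+,\psi^-)$ equals $\psi^\pm$ on $\{\pm y_2\ge0\}$. On the sphere $|y|=s$,
$$\tilde\psi(y)-\tilde\psi(0)\ge s(\log100-2)>2s .$$
Put $t_*=\tilde\psi(0)+s$. Then $\tilde\psi<t_*-s/2$ on a small closed ball $D$ about $0$, and $\tilde\psi>t_*+s/2$ on a thin closed shell about $|y|=s$. Choose a cutoff $\chi_*$ that passes from $1$ to $0$ within this shell.

*Step 3: uniformity.* The last two inequalities and (7) are open conditions on $\psi\in C^2$, on the metric in $C^1$, and on $1/P$. By compactness, finitely many choices of the data, namely the smooth functions $\psi^\pm-\psi$, the hyperplane $\{y_2=0\}$, and $s,t_*,D,\chi_*$, serve all ripe cells with $r$ and $1/P$ small. The bounds are uniform.

Undoing the normalization defines $w_Q=Pr(\tilde\psi-\psi)$, $t_Q$ and $\chi_Q$. By the uniform $C^3$ bounds, there are constants $\ell_1,\sigma_1\in(0,1)$ such that each of the two branches is $(\ell_1r,\sigma_1)$-regular, with gradient $\asymp P$, within distance $cr$ of its half of $Q$. This gives (M1) and (M2).

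Let $\rho_2$ be a small dyadic constant. The children are the maximal dyadic subcubes of relative side at most $\rho_2$ whose doubles lie in $Q$ and miss the hyperplane. Give them $\sigma_{Q'}=(\rho_{Q'}/\ell_1)^{1/8}$. For small $\rho_2$ they are cells and satisfy (M3). Those of relative side $\rho<\rho_2$ have total relative volume $O(\rho)$, which gives (4). Let $D_Q$ be the union of the children contained in $D$. For small $\rho_2$ we have $|D_Q|\ge c|Q|$.

By (M1) and (M3), the later modifications at any point are dominated by a geometric series with sum at most $C\rho_2Pr$, where $C$ is independent of $\rho_2$. Taking $\rho_2$ small gives (6). ∎

## 4. Filling the manifold with wells

A small constant $\epsilon>0$ will be fixed in Proposition 6. For large $k$ put
$$h=k^{-1-2\epsilon},\qquad\tau=k^{-\alpha\epsilon/4},\qquad r_0\in[\tau^{1/2},2\tau^{1/2})\text{ dyadic},\qquad d_0=r_0^{1/20}.$$

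The *roots* are the cubes of side $r_0$ whose doubles lie in one of our open sets, miss $\Sigma$, and lie in $\{d\ge2d_0\}$. They cover $M$ up to volume $Cd_0$. By Lemma 3, $\phi_0$ is $(cd_0,c'd_0^2)$-regular on their doubles. So each root is a cell, with $\phi_Q=\phi_0$ and $\sigma_Q=(r_0/(cd_0))^{1/8}\asymp d_0^{19/8}$. Its slope satisfies $r_0\le P_Q\le C$. For a root put $\rho_Q=r_0$. Then $\sigma_Q\ge\rho_Q^{1/8}$ holds for roots as well as for children.

Call a cell *active* if
$$\rho_Q\ge\tau,\qquad r_Q\ge hk^{-\epsilon},\qquad P_Q\ge\tau^3,\qquad kP_Qr_Q\ge k^\epsilon.\tag{8}$$
Roots are active. Starting from them, proceed recursively:

- On an active ripe cell with $r_Q\le h$, make the well move. Lemma 5 applies because $P_Q\ge k^{3\epsilon}$. We call this a *well cell*.
- On every other active cell, make the corrugation.
- On an inactive cell, stop.

There are finitely many active cells. Define
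$$\phi=\phi_0+\sum_{Q\text{ active}}w_Q .$$
Every active cell has $P_Qr_Q\le1$ and $r_Q\ge k^{-1-3\epsilon}$. By (M2), $\phi$ is $k^2$-Lipschitz.

**Proposition 6.** *There are $\epsilon,\delta>0$, independent of $g\in\mathcal G_0$, such that for large $k$ the sets $D_Q$ of the well cells cover $M$ up to $g_0$-volume less than $k^{-\delta}$.*

*Proof.* Choose a point $x$ uniformly in a root. Let $Q_0\supset\dots\supset Q_T$ be the cells containing $x$, where $Q_T$ is inactive. Then $T\le C\log k$. Write $r_j,\rho_j,P_j$ for their parameters, and use the filtration generated by the $Q_j$.

Let $J_j$ be the number of ripe cells among $Q_0,\dots,Q_{j-1}$. Let $S$ be the first index with $r_S\le h$, or $S=T$ if there is none. All moves before time $S$ are corrugations.

For $j<T$, inequality (4) gives
$$\mathbb E\big[\rho_{j+1}^{-16\alpha}\mid Q_j\big]\le\begin{cases}\rho_j^{-15\alpha}&\text{if $Q_j$ is not ripe},\\ \Lambda&\text{if $Q_j$ is ripe}.\end{cases}$$
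Hence both $\rho_j^{-16\alpha}-j\Lambda$ and
$$Y_j=r_j^{-\alpha}\rho_j^{-15\alpha}\Lambda^{-J_j}$$
are supermartingales up to time $T$. By (3), for a small constant $\beta\in(0,1)$,
$$Z_j=P_j^{-1}\Lambda^{\beta J_j}$$
is a supermartingale up to time $S$.

The first supermartingale gives $\mathbb E\rho_T^{-16\alpha}\le r_0^{-16\alpha}+C\log k\le2\tau^{-8\alpha}$. Also $Y_0,Z_0\le\tau^{-1/2}$ and $\mathbb E[Y_T/Y_S]\le1$. By Markov's inequality and the maximal inequality, outside an event of probability $O(\tau^{8\alpha})$,
$$\rho_j\ge\tau\ \ (j\le T),\qquad Y_j,Z_j\le\tau^{-1}\ \ (j\le S),\qquad Y_T\le\tau^{-1}Y_S.\tag{9}$$
Assume (9), and put $\theta=\alpha\beta$.

For $j\le S$ we have $\Lambda^{J_j}\ge\tau r_j^{-\alpha}$, and so $P_j\ge\tau^2r_j^{-\theta}$. Since $r_j\ge\tau h\ge k^{-1-3\epsilon}$, it follows that
$$P_j\ge\tau^2,\qquad kP_jr_j\ge k^{\theta-4\epsilon}\qquad(j\le S).$$
For $S<j\le T$, property (M3) gives $P_jr_j\ge P_Sr_S(r_j/r_S)^{C_0}$, with a constant $C_0$ independent of $\epsilon$. Here $r_j/r_S\ge\tau k^{-\epsilon}\ge k^{-2\epsilon}$. Now fix
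$$\epsilon=\theta/(5+2C_0).$$
Then $kP_jr_j\ge k^\epsilon$ for all $j\le T$. In particular $P_j\ge1$ for $j>S$.

Thus the only condition in (8) that $Q_T$ can violate is the second, so $r_T<hk^{-\epsilon}$. Since $r_S\ge\tau h$, the last inequality in (9) yields
$$\Lambda^{J_T-J_S}\ge\tau\,(r_S/r_T)^\alpha\rho_S^{15\alpha}\ge\tau^2k^{\alpha\epsilon}=k^{\alpha\epsilon/2}.$$
So on the event (9) the point $x$ lies in at least $c\log k$ well cells.

Whenever $Q_j$ is a well cell, the conditional probability that $Q_{j+1}\subset D_{Q_j}$ is at least $c$. The probability of meeting $c\log k$ well cells and missing all their sets $D_Q$ is therefore at most $(1-c)^{c\log k}$. This probability, the probability that (9) fails, and the volume outside the roots are each bounded by a negative power of $k$. ∎

The function $\phi$ is not smooth, but it can be touched from below by regular functions.

**Lemma 7.** *For each $y$ with $d(y)\ge d_0/8$ there are $\ell\in[k^{-2},\tau^3]$ and an $(\ell,\tau^5)$-regular function $\tilde\phi$ on $B(y,\ell)$, such that $\tilde\phi\le\phi$, $\ \tilde\phi(y)=\phi(y)$, and $p=\nabla\tilde\phi(y)$ satisfies*
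$$\tau^4\le|p|\le k^2,\qquad k\ell|p|\ge k^{\epsilon/2}.$$

*Proof.* If $Q'$ is active, the modifications made by $Q'$ and its descendants are supported at distance at least $c\tau r_{Q'}$ from $\partial Q'$. For $w_{Q'}$ this follows from (M1). For the descendants it holds because an active child has side at least $\tau r_{Q'}$ and has its double inside $Q'$.

If $y$ lies in no root, then $\phi=\phi_0$ on $B(y,\tau^3)$. Take $\ell=\tau^3$ and apply Lemma 3(iii).

Otherwise let $Q$ be the smallest active cell containing $y$, and put $\ell=\tau^3r_Q$. A maximal active cell not containing $y$ is either a root or a child of an active cell containing $y$. Its side is therefore at least $\tau r_Q$. Hence $\phi=\phi_Q+w_Q$ on $B(y,\ell)$. Take $\tilde\phi$ from (M2). It is $(\ell,c\tau^3\sigma_Q^{10})$-regular, and $\sigma_Q\ge\tau^{1/8}$. The bounds on $p$ follow from (8) and $P_Qr_Q\le1$. ∎

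## 5. An approximate eigenfunction

Fix $g\in\mathcal G_0$ and an integer $K\ge2$. Let $k^2=q(q+n-1)$, where the integer $q$ is large in terms of $g$ and $K$. In particular $g$ is round on $\{d\le2d_0\}$.

Constants may now depend on $g$ and $K$. The letter $A$ denotes exponents that depend **only on $n$** and may change from line to line. Write $\mathcal Jv=(v,\nabla v)$.

**Lemma 8 (wave packets).** *For each $y$ with $d(y)\ge d_0/8$ there are real functions $v_{y,0},\dots,v_{y,n}\in C_c^\infty(B(y,\tau^3))$ such that the vectors $e^{-k\phi(y)}\mathcal Jv_{y,i}(y)$ form an orthonormal basis of $\mathbb R\oplus T_yM$, and for $j\le K$,*
$$|\nabla^jv_{y,i}|\le k^{A(j+1)}e^{k\phi},\qquad|\nabla^j(\Delta+k^2)v_{y,i}|\le k^{-K}e^{k\phi}.\tag{10}$$

*Proof.* Take $\ell,\tilde\phi,p$ from Lemma 7, and let $e$ attain the maximum in $m(\tilde\phi)(y)$. Put
$$\langle p\rangle=(1+|p|^2)^{1/2},\quad\hat p=\frac p{\langle p\rangle},\quad\zeta=\hat p+ie,\quad\hbar=(k\ell\langle p\rangle)^{-1/2},\quad H=\frac{\ell\,\nabla^2\tilde\phi(y)}{\langle p\rangle}.$$
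Then $k^{-2}\le\hbar\le k^{-\epsilon/4}$, $\ |\hat p|\ge\tau^4/2$, and $|H|\le|\hat p|$. With the complex bilinear product, $\zeta\cdot\zeta=-\langle p\rangle^{-2}$.

*The phase.* By regularity,
$$\mu:=\frac{H(e,e)+H(\hat p,\hat p)}{1+|\hat p|^2}\quad\text{satisfies}\quad\tau^9/4\le\mu\le|\hat p|.$$
The matrix $R=H-\mu I$ satisfies $R(e,e)+R(\hat p,\hat p)=0$. This is exactly the compatibility condition for a real symmetric matrix $R'$ with $R'e=R\hat p$ and $R'\hat p=-Re$. Choose $R'$ with zero block on $\{e,\hat p\}^\perp$. Then $|R'|\le C|R|/|\hat p|\le C$, and $\Gamma=R+iR'$ satisfies $\Gamma\zeta=0$.

Use scaled normal coordinates $\exp_y(\ell\hbar X)$, $|X|\le\hbar^{-1/4}$, and put
$$\Psi=\hbar^{-1}\zeta\cdot X+\tfrac12\Gamma(X,X).$$
Taylor's formula gives
$$k(\tilde\phi-\phi(y))=\hbar^{-1}\hat p\cdot X+\tfrac12H(X,X)+O(\hbar|X|^3).$$
Since $\tilde\phi\le\phi$, we obtain
$$|e^{k\phi(y)+\Psi}|\le Ce^{k\phi}e^{-\mu|X|^2/2}.\tag{11}$$

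*The amplitude.* Conjugation by $e^\Psi$ replaces $\partial_X$ by $\partial_X+\hbar^{-1}\zeta+\Gamma X$. We have $k^2\ell^2\hbar^2=-\hbar^{-2}\zeta\cdot\zeta$ and $\Gamma\zeta=0$, and the metric has no linear term in normal coordinates. Expanding its coefficients by Taylor's formula therefore gives the formal expansion
$$e^{-\Psi}\ell^2\hbar^2(\Delta+k^2)e^\Psi\sim2\hbar^{-1}\zeta\cdot\partial_X+\sum_{j\ge0}\hbar^jT_j .$$
Each $T_j$ is a differential operator with polynomial coefficients, bounded uniformly in $y$ and $k$, that raises degrees by at most $j+2$.

Start with $a_0=1$, or with $a_0=\eta\cdot X$ where $\zeta\cdot\eta=0$. Solve successively
$$2\zeta\cdot\partial_Xa_j=-\sum_{i<j}T_{j-1-i}\,a_i,\qquad a_j=0\text{ on }\{e\cdot X=0\}.$$
Since $\zeta\cdot e=i$, integration along $\zeta$ gives polynomial solutions of degree at most $3j+1$. Their coefficients are bounded by $C_j$ times the norm of $a_0$.

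Let $a=\sum_{j\le N}\hbar^ja_j$. If $a_0$ has norm one, then on $|X|\le\hbar^{-1/4}$ the term $\hbar^{i+j}T_ja_i$ and its derivatives are $O(\hbar^{(i+3j-3)/4})$. Only terms with $i+j\ge N$ remain uncancelled. The Taylor remainders of the metric are smaller than any given power of $\hbar$ if the expansion is long enough, because $|\hbar X|\le\hbar^{3/4}$. So the conjugated operator maps $a$ to $O(\hbar^{N/4-1})$, together with $K$ derivatives, while $a$ and its derivatives are $O(\hbar^{-1/4})$.

Put
$$v=\chi(\hbar^{1/4}X)\operatorname{Re}\big(e^{k\phi(y)+\Psi}a\big),$$
where $\chi$ is supported in the unit ball and equals $1$ on the ball of radius $1/2$. Where the cutoff varies, $\mu|X|^2\ge k^{\epsilon/9}$. By (11), the cutoff errors are smaller than $e^{k\phi}$ by any power of $k$. Each derivative on $M$ costs at most $C/(\ell\hbar^2)=Ck\langle p\rangle\le Ck^3$. Thus $v$ satisfies the first bound in (10). By taking $N$ large, it satisfies the second with any prescribed power of $k$.

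*The jets.* For a real unit vector $\eta'$ put
$$\eta=\eta'+i\big((\hat p\cdot\eta')e-(e\cdot\eta')\hat p/|\hat p|^2\big).$$
Then $\zeta\cdot\eta=0$ and $|\eta|\le C\tau^{-4}$. The corresponding packet vanishes at $y$, and
$$e^{-k\phi(y)}\partial_Xv(0)=\eta'+O(\hbar\tau^{-4})=\eta'+o(1).$$
The packet with $a_0=1$ has value $e^{k\phi(y)}$ at $y$. Let $\eta'$ run over an orthonormal basis. Linear combinations of these $n+1$ packets, with coefficients at most $k^A$, have the required jets. ∎

**Proposition 9.** *Let $E_k^\pm$ be as in Theorem 2. There is a real $u\in C^\infty(M)$ that satisfies (1), is a positive multiple of $\operatorname{Re}z^q$ on $\{d\le d_0/10\}$, has $\mathcal Ju\neq0$ everywhere, and satisfies, for $j\le K$,*
$$|\nabla^ju|\le k^{A(j+1)}|\mathcal Ju|,\qquad|\nabla^j(\Delta+k^2)u|\le k^{A-K}|\mathcal Ju|.\tag{12}$$

*Proof.* We add functions of three kinds.

*Near $\gamma$.* Let $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. Put
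$$v_\gamma=e^{kd_0^2/32}\chi(d/d_0)\operatorname{Re}z^q .$$
The spherical harmonic $\operatorname{Re}z^q$ has eigenvalue $k^2$. Near $\gamma$ its jet has norm at least $|z|^q$, and its $j$-th derivatives are $O(k^j|z|^q)$. For $d\le d_0$ we have $\phi=-a\sin^2d$, and since $q=k+O(1)$,
$$ce^{-kd^2}\le|z|^qe^{-k\phi}\le Ce^{-kd^2/4}.$$
So the cutoff errors carry a factor $e^{-kd_0^2/32}$ relative to $e^{k\phi}$, while
$$|\mathcal Jv_\gamma|\ge ce^{kd_0^2/64}e^{k\phi}\qquad\text{for }d\le d_0/8.\tag{13}$$
Note that $kd_0^2\ge k^{1/2}$.

*In the wells.* Let $Q$ be a well cell. On the concentric coordinate ball of radius $c/k$, with $c$ small, solve $(\Delta+k^2)\omega_Q=0$ with boundary value $1$. Then $1\le\omega_Q\le2$, and $|\nabla^j\omega_Q|\le C_jk^j$ on $Q$. Put
$$v_Q=e^{kt_Q}\chi_Q\,\omega_Q .$$
By (6) and (8), the cutoff errors carry a factor $e^{-ck^\epsilon}$ relative to $e^{k\phi}$, while
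$$v_Q\ge e^{ck^\epsilon}e^{k\phi}\qquad\text{on }D_Q.\tag{14}$$

Let $Q^*$ be the largest cell containing $Q$ that has side at most $h$. Its diameter is less than $k^{-1-\epsilon}$, so it meets at most one of $E_k^\pm$. Put $s_Q=1$ if it meets $E_k^+$, and $s_Q=-1$ otherwise. Define
$$u_0=v_\gamma+\sum_Qs_Qv_Q .$$
Each point lies in at most $C\log k$ well cells, and these all have the same sign. No well cell meets the support of $v_\gamma$. There is therefore no cancellation in $u_0$, and for $j\le K$,
$$|\nabla^ju_0|\le k^{A(j+1)}\big(|\mathcal Ju_0|+e^{k\phi}\big),\qquad|\nabla^j(\Delta+k^2)u_0|\le k^{-K}e^{k\phi}.$$

*The packets.* The maps $e^{-k\phi}\mathcal Jv_{y,i}$ are $k^A$-Lipschitz. So there is a net $\mathcal Y\subset\{d\ge d_0/8\}$ of at most $k^A$ points with the following property: for each $x$ with $d(x)\ge d_0/8$ there is $y\in\mathcal Y$ such that the $n+1$ vectors $e^{-k\phi(x)}\mathcal Jv_{y,i}(x)$ span a parallelepiped of volume at least $1/2$. Put
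$$u=u_0+\sum_{y\in\mathcal Y}\sum_{i=0}^n\xi_{y,i}\,v_{y,i},$$
with independent $\xi_{y,i}$ uniform on $[-1,1]$.

For every choice of coefficients, $|\mathcal J(u-u_0)|\le k^Ae^{k\phi}$. By (14), $s_Qu>0$ on every $D_Q$. Hence (1) follows from Proposition 6. Also $u=v_\gamma$ on $\{d\le d_0/10\}$, and for $j\le K$,
$$|\nabla^ju|\le k^{A(j+1)}\big(|\mathcal Ju|+e^{k\phi}\big),\qquad|\nabla^j(\Delta+k^2)u|\le k^{A-K}e^{k\phi}.\tag{15}$$

It remains to choose the coefficients so that $\Xi=e^{-k\phi}|\mathcal Ju|$ is at least $k^{-A}$ everywhere. Let $0<s<1/2$. For each $x$,
$$\mathbb P\big(\Xi(x)\le2s\big)\le Cs^{n+1}.$$
If $d(x)\le d_0/8$, this follows from (13). Otherwise it follows by conditioning on all coefficients except the $n+1$ attached to the net point above. So the expected volume of $\{\Xi\le2s\}$ is at most $Cs^{n+1}$.

By (15), $|\nabla\Xi|\le k^A(1+\Xi)$ almost everywhere. If $\min\Xi\le s$, then $\{\Xi\le2s\}$ contains a ball of radius $sk^{-A}/2$. Markov's inequality gives $\mathbb P(\min\Xi\le s)\le Csk^{nA}$, which is less than $1$ for $s=k^{-nA-1}$. For coefficients with $\min\Xi>s$, (15) implies (12). ∎

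## 6. Exact eigenfunctions

**Proposition 10.** *Let $g\in\mathcal G_0$, and let $E_k^\pm$ be as in Theorem 2. Given a $C^\infty$ neighbourhood of $g$, for all large $q$ it contains a metric in $\mathcal G_0$ for which $k^2=q(q+n-1)$ is a simple eigenvalue with an eigenfunction satisfying (1).*

*Proof.* Take $u$ from Proposition 9. Call a function or tensor *negligible* if, for any given $s$ and $N$, its $C^s$ norm is at most $k^{-N}$ when first $K$ and then $k$ are large enough. We will only multiply $u$ by positive functions, so (1) is preserved.

*Step 1: an exact equation with a potential.* Put
$$F=(\Delta+k^2)u,\qquad b=-\frac F{2(u^2+|\nabla u|^2)},\qquad U=e^{bu}u .$$
Since $F+2b|\nabla u|^2=-2bu^2$, direct computation gives $(\Delta+k^2)U=VU$, where
$$V=-2bu+2\langle\nabla b,\nabla u\rangle+\Delta(bu)+|\nabla(bu)|^2 .$$
By (12), $|\nabla^jb|\le k^{A_j-K}/|\mathcal Ju|$ for $j\le K$, with $A_j$ independent of $K$. So $V$ is negligible. On $\{d\le d_0/10\}$ we have $V=0$ and $U=u$.

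*Step 2: a conformal factor.* Let $\nu=(n+2)/(n-2)$. We solve
$$\Delta\Omega+(k^2-V)\Omega=k^2\Omega^\nu.\tag{16}$$
With $\Omega=1+\omega$, this reads
$$\omega=\big(\Delta-(\nu-1)k^2\big)^{-1}\Big[V(1+\omega)+k^2\big((1+\omega)^\nu-1-\nu\omega\big)\Big].$$
On the Sobolev algebra $H^s$, $s>n/2$, normed using $1-\Delta$, the inverse has norm at most $((\nu-1)k^2)^{-1}$. The contraction principle gives a solution with $\|\omega\|_{H^s}\le Ck^{-2}\|V\|_{H^s}$. It is smooth by elliptic regularity. Taking $s$ large, $\omega$ is negligible.

To keep the metric round near $\gamma$, put $\Omega_1=1+\chi\omega$. Here $\chi$ is a fixed cutoff function of $d/d_0$, equal to $0$ for $d\le d_0/40$ and to $1$ for $d\ge d_0/20$. Define
$$g_1=\Omega_1^{4/(n-2)}g,\qquad U_1=U/\Omega_1 .$$
The formula $\Delta_{g_1}f=\Omega_1^{-\nu-1}\operatorname{div}_g(\Omega_1^2\nabla f)$ gives
$$\Delta_{g_1}U_1=-k^2\varrho\, U_1,\qquad\varrho=\frac{\Delta\Omega_1+(k^2-V)\Omega_1}{k^2\Omega_1^\nu}.$$
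The function $\varrho-1$ is negligible. By (16) and the vanishing of $V$ near $\gamma$, it is supported in the shell $d_0/40\le d\le d_0/20$.

*Step 3: correcting the shell.* On the round sphere,
$$|\nabla\operatorname{Re}z^q|^2=q^2\big(|z|^{2q-2}-(\operatorname{Re}z^q)^2\big)\ge q^2|z|^{2q-2}\sin^2d.\tag{17}$$
So on the shell the unit form $\vartheta=dU_1/|dU_1|_{g_1}$ is well defined. Its $j$-th derivatives are bounded by $k^{A_j}$, with $A_j$ independent of $K$. Put
$$g_2=\varrho\,\vartheta\otimes\vartheta+\varrho^{1/(n-1)}(g_1-\vartheta\otimes\vartheta)$$
on the shell, and $g_2=g_1$ elsewhere. This multiplies the volume density by $\varrho$ and the gradient of $U_1$ by $\varrho^{-1}$. Therefore
$$\Delta_{g_2}U_1=\varrho^{-1}\Delta_{g_1}U_1=-k^2U_1 .$$
The difference $g_2-g$ is negligible and vanishes near $\gamma$. So $g_2$ lies in $\mathcal G_0$ and in the given neighbourhood.

*Step 4: making the eigenvalue simple.* Choose a small ball $B\subset\{0<d<d_0/40\}$ on which $\operatorname{Im}z^q\ne0$. There $dU_1$ and $d|z|$ are independent. By (17), $|\nabla U_1|$ is not constant on any open piece of a level set of $U_1$ in $B$.

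Suppose that $v$ is an eigenfunction with eigenvalue $k^2$ that is not a multiple of $U_1$. Let $\Pi$ be the orthogonal projection onto $(\nabla U_1)^\perp$, and put $X=\Pi\nabla v$ on $B$. If $X\equiv0$, then locally $v=\Phi(U_1)$, and
$$\Phi''(U_1)|\nabla U_1|^2=k^2\big(U_1\Phi'(U_1)-\Phi(U_1)\big).$$
This forces $\Phi''=0$, and then $v$ is locally a multiple of $U_1$, contradicting unique continuation. So $X\not\equiv0$.

Take $0\le\chi\in C_c^\infty(B)$ with $\chi X\not\equiv0$, and put
$$\mathsf S=\chi\Big(X\otimes X-\frac{|X|^2}{n-1}\Pi\Big).$$
This symmetric endomorphism is trace-free and annihilates $\nabla U_1$. Since $n\ge3$, we have $\int\langle\mathsf S\nabla v,\nabla v\rangle>0$. The metrics $g_2(e^{t\mathsf S}\cdot,\cdot)$ have the same volume density and the same gradient of $U_1$. So $U_1$ remains an eigenfunction with eigenvalue $k^2$.

The multiplicity of $k^2$ is strictly smaller for small $t\neq0$. Otherwise, by continuity of spectral projections, there would be eigenfunctions $v_t$ with eigenvalue $k^2$ converging to $v$ in $H^1$ along a sequence $t\to0$. The two weak eigenvalue equations give
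$$\int\big\langle(e^{-t\mathsf S}-I)\nabla v_t,\nabla v\big\rangle=0 .$$
Dividing by $t$ and letting $t\to0$ gives a contradiction.

The perturbation does not change $|\nabla U_1|$, so the argument can be repeated. After finitely many arbitrarily small perturbations supported in $B$, the eigenvalue $k^2$ is simple. ∎

*Proof of Theorem 2.* Take $\epsilon$ and $\delta$ from Proposition 6. For $i\in\mathbb N$, let $\mathcal O_i$ be the set of $g\in\mathcal G$ that have, for some $k\ge i$, a simple eigenvalue $\lambda$ with $|\lambda-k^2|<1$ and a corresponding eigenfunction satisfying (1).

A simple eigenvalue and its suitably normalized eigenfunction depend continuously on the metric, the latter in $C^0$. The left side of (1) is upper semicontinuous under uniform convergence of $u$. Hence $\mathcal O_i$ is open in $\mathcal G$. It is dense by Proposition 10, since $\mathcal G_0$ is dense in $\mathcal G$. Every metric in the residual set $\bigcap_i\mathcal O_i$ has the required property. ∎
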